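\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sol}{\mathrm{sol}}

\begin{document}

\title[Yang-Mills on bounded domains]{Large-data global well-posedness for the Yang-Mills equations on bounded three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic Yang-Mills equations with bag boundary conditions are globally well-posed for $H^2\times H^1$ data of any size, on every compact oriented three-dimensional Riemannian manifold with smooth boundary. This includes all smooth bounded domains in $\R^3$. Smooth compatible data give solutions which remain smooth for all time. Following the treatment of the Klein-Gordon-Schr\"odinger system on the half line in \cite{CT}, we remove the boundary by reflection and iterate a short-time estimate governed by a conservation law. The reflected metric is only Lipschitz, and the main new ingredient is a null form estimate for such metrics with at most a logarithmic loss.
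\end{abstract}

\maketitle

\section{Introduction}

We study the Yang-Mills equations in a region with a reflecting wall. This is the classical model of a gluon field confined to a static bag \cite{bag}. Let $\Omega$ be a compact, connected, oriented, smooth Riemannian $3$-manifold with smooth boundary and unit normal $\nu$. Let $G\subset U(m)$ be a compact Lie group, and give its Lie algebra $\g$ the inner product $-\operatorname{tr}(ab)$. For $\g$-valued vector fields we write, in an oriented orthonormal frame,
\begin{gather*}
[U\times V]_i=\epsilon_{ijk}[U_j,V_k],\qquad [U\cdot V]=[U_j,V_j],\\
\curl_AU=\curl U+[A\times U],\qquad \dv_AU=\dv U+[A\cdot U].
\end{gather*}
The magnetic field of a potential $A$ is $B=\curl A+\frac12[A\times A]$. In the temporal gauge the initial-boundary value problem is
\begin{equation}\label{YM}
\begin{cases}
\partial_tA=E,\quad \partial_tE=-\curl_AB,\quad \dv_AE=0 &\text{in }\R\times\Omega,\\
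\nu\cdot A=0,\quad \nu\cdot E=0,\quad \nu\times B=0&\text{on }\R\times\partial\Omega,\\
(A,E)|_{t=0}=(A^0,E^0).
\end{cases}
\end{equation}
The boundary conditions on $E$ and $B$ are the bag conditions. They are gauge invariant, and they make the energy $\EE=\frac12\|E\|_{L^2}^2+\frac12\|B\|_{L^2}^2$ a conserved quantity. The condition $\nu\cdot A=0$ is only a normalization of the gauge; see Lemma \ref{initial_gauge}.

Without a boundary the problem is well understood. Local solutions were constructed in \cite{Se2} and \cite{GV}. Eardley and Moncrief \cite{EM} proved global existence on $\R^3$ for large $H^2\times H^1$ data, using the fundamental solution of the wave equation. Klainerman and Machedon \cite{KM2} reached the energy space by means of their null form estimates \cite{KM1}; see also \cite{Oh}. Globally hyperbolic space-times are treated in \cite{CS} and \cite{Gh}.

In a bag, Schwarz and \'Sniatycki \cite{SSn} proved existence and uniqueness locally in time, allowing also a Dirac field. For the parabolic analogue of \eqref{YM}, global existence is due to Charalambous and Gross \cite{CG}. To our knowledge, global existence for \eqref{YM} with large data has been open even when $\Omega$ is a ball in $\R^3$. Both of the classical methods meet an obstruction there. Waves which glide along the boundary form caustics, and the fundamental solution is strictly worse than on $\R^3$ \cite{ILP}. The null form estimates we know of with variable coefficients require either a strictly concave boundary or control of second derivatives of the metric \cite{SS1}, \cite{T2}. Strichartz estimates on general domains are available and suffice for the quintic wave equation \cite{BLP}, \cite{BSS}. They do not control the derivative nonlinearity of \eqref{YM} at the level of the energy.

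The cross product of two tangent fields is normal. Hence, when $\nu\cdot A=0$, the condition $\nu\times B=0$ is equivalent to $\nu\times\curl A=0$. We therefore work in the linear space
\[
\HH=\{(A,E)\in H^2(\Omega)\times H^1(\Omega):\ \nu\cdot A=\nu\cdot E=0,\ \nu\times\curl A=0\text{ on }\partial\Omega\}.
\]

\begin{definition}
A solution of \eqref{YM} on an interval $I$ is a pair $(A,E)\in C(I;\HH)$ which satisfies the equations as distributions. The problem is globally well-posed in $\HH$ if every $(A^0,E^0)\in\HH$ with $\dv_{A^0}E^0=0$ gives rise to a unique solution on $\R$, and this solution depends continuously on the data in $C([-T,T];\HH)$ for every $T$.
\end{definition}

Let $\nabla_A=\nabla+[A,\cdot\,]$. We measure regularity by the gauge invariant quantity
\[
X(t)=2+\|\nabla_AE(t)\|_{L^2}+\|\nabla_AB(t)\|_{L^2}.
\]

\begin{theorem}\label{main}
For every $\Omega$ and $G$ as above, \eqref{YM} is globally well-posed in $\HH$. The energy is conserved, and
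\begin{equation}\label{growth}
\log X(t)\le Ce^{C|t|}\log X(0),
\end{equation}
where $C$ depends only on $\Omega$, $G$ and $\EE$.
\end{theorem}

We call smooth data \emph{compatible} if $\dv_{A^0}E^0=0$ and all the derivatives $\partial_t^j(A,E)|_{t=0}$, $j\ge0$, computed formally from the evolution equations, belong to $\HH$. This is necessary for the existence of a smooth solution.

\begin{theorem}\label{smooth}
For smooth compatible data the solution is smooth on $\R\times\Omega$, up to the boundary.
\end{theorem}

\begin{remark}
No assumption is made on the size or symmetry of the data, or on the curvature of $\partial\Omega$. The regularity is that of the Eardley-Moncrief theorem. Because of the logarithm in Proposition \ref{null}, we do not obtain well-posedness in the energy space. We do not treat matter fields or other boundary conditions.
\end{remark}

The plan of the proof comes from Compaan and Tzirakis \cite{CT}, who adapted the iteration of \cite{CHT} to the half line. They pass to odd extensions of the wave field and of its forcing, so that the boundary term disappears and whole-space bilinear estimates apply. They then use a conserved norm to show that the local time steps have an infinite sum. We reflect the normal component of the field oddly and the tangential components evenly. We then show that $X$ grows by at most a fixed factor in time $c/\log X$, with constants depending only on the energy. These steps also have an infinite sum, as in the argument of Brezis and Gallou\"et \cite{BG}.

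The difficulty is that reflection across a curved boundary produces a metric which is merely Lipschitz. The direction of a wave can then change by $\theta$ in time $\theta$. We use no parametrix. Instead, an interaction virial identity shows that two waves meeting at an angle $\theta$ obey the Euclidean bilinear estimate on time intervals of length $\theta$. Adding up these intervals costs $\theta^{-1/2}$, while the null form supplies a factor $\theta$.

Several other ideas are borrowed. The passage to a Lipschitz metric, with time intervals whose length is an angle, is used by Smith and Sogge \cite{SS2} and in \cite{BSS}. There the angle is taken with the boundary, and here it is taken between the two waves. Bilinear virial identities are due to Planchon and Vega \cite{PV}, and Planchon \cite{P} combined them with a logarithmic argument for the cubic Schr\"odinger equation on domains. Physical space proofs of the Euclidean null form estimates were given in \cite{KRT} and \cite{WZ}. The parabolic gauge of Section \ref{gaugesec} was used for the Chern-Simons-Schr\"odinger system in \cite{LST}.

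The paper is arranged as follows. The rest of this section fixes notation, sets up the integral equation and lists the known results that we use. Section \ref{estsec} contains the linear and nonlinear estimates. Section \ref{localsec} gives the local theory, and Section \ref{gaugesec} constructs the gauge. The two theorems are proved in Section \ref{globalsec}. The bilinear estimate for Lipschitz metrics is proved in Section \ref{proofsec}, and a commutator lemma in Appendix \ref{app}.

\subsection{Notation \& Function Spaces}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Constants may always depend on $\Omega$ and $G$. We set $\lb x\rb=(1+|x|^2)^{1/2}$, and $\lb\cdot,\cdot\rb$ is the $L^2$ inner product. Repeated indices are summed. Mixed norms $L^pL^q$ are taken over a compact time interval $I$ with $|I|\le1$.

Let $L^2_\sol$ be the orthogonal complement of $\nabla H^1(\Omega)$ among vector fields. It consists of the fields with $\dv u=0$ and $\nu\cdot u=0$. Let $\PP$ be the orthogonal projection onto it, and put $H^1_\sol=H^1\cap L^2_\sol$. We write $\Delta_\nu$ for the Neumann Laplacian, and we define $\Delta_\nu^{-1}$ to be zero on constants. Thus
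\begin{equation}\label{leray}
u-\PP u=\nabla\Delta_\nu^{-1}\dv u\qquad\text{if }u\in H^1,\ \nu\cdot u=0.
\end{equation}
Let $L=\curl\curl-\nabla\dv$, with domain $\mathcal D=\{u\in H^2:\nu\cdot u=0,\ \nu\times\curl u=0\}$.

The space $S(I)$ consists of those $u\in C(I;H^1_\sol)$ for which there exist $u'\in C(I;L^2_\sol)$, $f\in L^1H^1_\sol$ and $h\in L^1L^2_\sol$ with
\begin{equation}\label{maxwell}
\partial_tu=u'+f,\qquad \partial_t\lb u',w\rb=-\lb\curl u,\curl w\rb+\lb h,w\rb\quad\text{for all }w\in H^1_\sol.
\end{equation}
Its norm is the infimum, over all such representations, of
\begin{equation}\label{Snorm}
\|u\|_{L^\infty H^1}+\|u'\|_{L^\infty L^2}+\|f\|_{L^1H^1}+\|h\|_{L^1L^2}.
\end{equation}

On $\R^3$, let $\gamma^{ij}(x)$ be a real symmetric matrix which is bounded, Lipschitz and uniformly positive definite. The space $Z(I)$ consists of the scalar functions $u\in C(I;H^1(\R^3))$ with
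\[
\partial_tu=u'+f,\qquad\partial_tu'=\partial_i(\gamma^{ij}\partial_ju)+h,\qquad u'\in C(I;L^2),
\]
again normed by the infimum of \eqref{Snorm}. The letters $K,M,N\ge1$ denote dyadic numbers, and $u_N=P_Nu$ is the inhomogeneous Littlewood-Paley decomposition. For $N\ge2$ the symbol of $P_N$ is supported in $N/2\le|\xi|\le2N$. The null forms are
\[
Q_{ij}(u,v)=\partial_iu\,\partial_jv-\partial_ju\,\partial_iv.
\]

\subsection{Fixed-Point Equation Formulation}

As in \cite{EM} and \cite{SSn}, we use the constraint $\dv_AE=0$ to rewrite the gradient part of $E$. For $\mathbf U=(A,E)$ set
\begin{align*}
\mathcal A\mathbf U&=(\PP E,\,-\curl\curl A),\\
F(\mathbf U)&=\bigl(-\nabla\Delta_\nu^{-1}[A\cdot E],\ -\tfrac12\curl[A\times A]-[A\times B]\bigr).
\end{align*}
On solenoidal fields $\mathcal A$ generates the wave group of $L$, and on gradients it vanishes. By (H2) below, $e^{t\mathcal A}$ is a strongly continuous group on $\HH$. By \eqref{leray}, every solution of \eqref{YM} satisfies
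\begin{equation}\label{duhamel}
\mathbf U(t)=e^{t\mathcal A}\mathbf U(0)+\int_0^te^{(t-s)\mathcal A}F(\mathbf U(s))\,ds.
\end{equation}

\subsection{Fundamental Estimates}

We use three standard facts from Hodge theory; see \cite{Sch}.
\begin{itemize}
\item[(H1)] Let $k\ge0$ be an integer and $2\le p<\infty$. Suppose $u\in H^1$ satisfies $\nu\cdot u=0$ or $\nu\times u=0$, and $\dv u,\curl u\in W^{k,p}$. Then $u\in W^{k+1,p}$ and
\[
\|u\|_{W^{k+1,p}}\lesssim\|\dv u\|_{W^{k,p}}+\|\curl u\|_{W^{k,p}}+\|u\|_{L^2}.
\]
\item[(H2)] The operator $L$ is self-adjoint and nonnegative, with compact resolvent and form domain $\{u\in H^1:\nu\cdot u=0\}$. It commutes with $\PP$, and $\PP$ is bounded on each $H^k$.
\item[(H3)] If $W\in H^1$ and $\nu\times W=0$, then $\lb\curl W,w\rb=\lb W,\curl w\rb$ for all $w\in H^1$. In particular $\curl W\in L^2_\sol$.
\end{itemize}
Expanding in eigenfunctions of $L$, we see that solutions of \eqref{maxwell} satisfy, for $t_0\in I$,
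\begin{equation}\label{energy}
\|u\|_{L^\infty H^1}+\|u'\|_{L^\infty L^2}\lesssim\|u(t_0)\|_{H^1}+\|u'(t_0)\|_{L^2}+\|f\|_{L^1H^1}+\|h\|_{L^1L^2}.
\end{equation}
The spectral theorem and the dual of the embedding $H^{3/8}\subset L^{8/3}$ give, for $0<t\le1$,
\begin{equation}\label{heat}
\|e^{t\Delta_\nu}f\|_{H^{8/5}}\lesssim\min\bigl\{t^{-4/5}\|f\|_{L^2},\ t^{-79/80}\|f\|_{L^{8/5}}\bigr\}.
\end{equation}

The commutator theorem of Coifman and Meyer \cite{CM} states that $\|\nabla[m(D),b]f\|_{L^2}\lesssim\|\nabla b\|_{L^\infty}\|f\|_{L^2}$ on $\R^3$ if $|\partial^\alpha m|\lesssim_\alpha\lb\xi\rb^{-|\alpha|}$ for all $\alpha$. Taking $m(D)=\sum\pm P_N$ and averaging over the signs, we get
\begin{equation}\label{CMeq}
\sum_N\|\nabla[P_N,b]f\|_{L^2}^2\lesssim\|\nabla b\|_{L^\infty}^2\|f\|_{L^2}^2.
\end{equation}

A gauge transformation $g:\Omega\to G$ acts by $A^g=g^{-1}Ag+g^{-1}\nabla g$, $E^g=g^{-1}Eg$ and $B^g=g^{-1}Bg$. We need Uhlenbeck's weak compactness theorem on manifolds with boundary.

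\begin{lemma}[{\cite{U}, \cite[Theorem A]{We}}]\label{uhl}
If $A_n\in H^1(\Omega)$ and the magnetic fields $B_n$ are bounded in $L^2$, then there are $g_n\in H^2(\Omega;G)$ such that a subsequence of $A_n^{g_n}$ converges weakly in $H^1$.
\end{lemma}

\section{A Priori Estimates}\label{estsec}

\subsection{Linear Estimates}

Cover $\Omega$ by finitely many charts. Near $\partial\Omega$ we use boundary normal coordinates, in which $\Omega=\{x_3\ge0\}$ and the inverse metric satisfies $\gamma^{33}=1$ and $\gamma^{13}=\gamma^{23}=0$. In each chart choose a cutoff $\zeta$, with $\partial_3\zeta=0$ on the boundary, so that the relative interiors of the sets $\{\zeta=1\}$ cover $\Omega$.

We extend $\gamma$ from a neighborhood of $\operatorname{supp}\zeta$ to the half space, keeping its block form and making it constant outside a compact set. We then extend it evenly in $x_3$. The result is Lipschitz on $\R^3$.

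For a vector field $u$ with covariant components $u_a$, let $\mathsf E_au$ be the even extension of $\zeta u_a$ if $a=1,2$, and the odd extension if $a=3$. In interior charts no reflection is made. On fields with $\nu\cdot u=0$, the maps $\mathsf E_a$ are bounded in $H^1$ and in $W^{1,4}$.

\begin{lemma}\label{reflect}
We have $\|\mathsf E_au\|_{Z(I)}\lesssim\|u\|_{S(I)}$.
\end{lemma}

\begin{proof}
If $u\in\mathcal D$, then $u_3=0$ and $\partial_3u_a=\partial_au_3=0$ on $x_3=0$ for $a=1,2$. Hence $\mathsf E_au\in H^2(\R^3)$ for all $a$. The principal part of $L$ is $-\gamma^{ij}\partial_i\partial_j$, acting on each component, and the operator $\partial_i\gamma^{ij}\partial_j$ commutes with the reflection. Therefore
\[
\mathsf E_aLu=-\partial_i(\gamma^{ij}\partial_j\mathsf E_au)+\mathsf R_au,
\]
where $\mathsf R_a:H^1(\Omega)\to L^2(\R^3)$ is bounded. Project \eqref{maxwell} onto the first $n$ eigenfunctions of $L$, apply $\mathsf E_a$, and let $n\to\infty$. This represents $\mathsf E_au$ in $Z(I)$ by the triple $(\mathsf E_au',\mathsf E_af,\mathsf E_ah-\mathsf R_au)$.
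\end{proof}

The next result is the main estimate of the paper. Its proof is in Section \ref{proofsec}.

\begin{proposition}\label{bilinear}
To each $u\in Z(I)$ one can assign numbers $\alpha_N(u)\ge0$ with $\sum_N\alpha_N(u)^2\lesssim\|u\|_Z^2$, such that for all $u,v\in Z(I)$
\begin{align}
\|P_KQ_{ij}(u_M,v_N)\|_{L^2L^2}&\lesssim\min(K,M,N)\,\alpha_M(u)\alpha_N(v),\label{B1}\\
\|P_KQ_{ij}(\partial_k\Delta^{-1}u_M,v_N)\|_{L^2L^2}&\lesssim\frac{\min(K,M,N)}{M}\,\alpha_M(u)\alpha_N(v)\quad(M\ge2),\label{B2}\\
\|u_N\|_{L^4L^4}&\lesssim N^{-5/12}\alpha_N(u).\label{B3}
\end{align}
The constants depend only on $\gamma$.
\end{proposition}

The exponent in \eqref{B3} is that of Tataru's Strichartz estimate for Lipschitz metrics \cite{T1}. We include it because it follows from the same proof.

\subsection{Nonlinear Estimates}

The quadratic part of the Yang-Mills nonlinearity is given by the symmetric form
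\[
\NN(U,V)=\PP\bigl(\curl[U\times V]+[U\times\curl V]+[V\times\curl U]\bigr).
\]
By H\"older's and Sobolev's inequalities,
\begin{equation}\label{easy}
\|\NN(U,V)\|_{L^2}\lesssim_q\|U\|_{W^{1,q}}\|V\|_{H^1}\qquad\text{for }q>3.
\end{equation}
For solenoidal waves we can almost replace $W^{1,q}$ by $H^1$.

\begin{proposition}\label{null}
For $\g$-valued $u,v\in S(I)$ and $\Lambda\ge2$, we have $\|u\|_{L^4L^8}\lesssim\|u\|_S$ and
\[
\|\NN(u,v)\|_{L^1L^2}\lesssim\Bigl((|I|\log\Lambda)^{1/2}\|u\|_S+\Lambda^{-1/4}\|u\|_{L^1W^{1,4}}\Bigr)\|v\|_S.
\]
\end{proposition}

\begin{proof}
The first bound follows from Lemma \ref{reflect}, \eqref{B3} and Bernstein's inequality, since $\frac38<\frac5{12}$.

For the second, we begin by summing the dyadic estimates. Let $U,V\in Z(I)$, and write $\alpha_M=\alpha_M(U)$ and $\beta_N=\alpha_N(V)$. In each nonzero term the two largest of $K,M,N$ are comparable. Using orthogonality for $N\gg M$, we obtain from \eqref{B2} and \eqref{B1}
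\begin{align*}
\|Q_{ij}(\partial_k\Delta^{-1}U_M,V)\|_{L^2L^2}&\lesssim\alpha_M\|\beta\|_{\ell^2},\\
\|Q_{ij}(U_M,V_N)\|_{L^2H^{-1}}&\lesssim(\log2M)^{1/2}\min\Bigl(\frac MN,\frac NM\Bigr)\alpha_M\beta_N.
\end{align*}
The logarithm comes from the square sum in $K$ when $M\approx N$. The Cauchy-Schwarz inequality gives
\begin{multline}\label{summed}
\sum_{2\le M\le\Lambda}\|Q_{ij}(\partial_k\Delta^{-1}U_M,V)\|_{L^1L^2}+\|Q_{ij}(P_{\le\Lambda}U,V)\|_{L^1H^{-1}}\\
\lesssim(|I|\log\Lambda)^{1/2}\|U\|_Z\|V\|_Z.
\end{multline}
For the remaining frequencies we place $P_{>\Lambda}U$ in $L^\infty$ or in $L^4$. At each time,
\begin{equation}\label{tail}
\|P_{>\Lambda}U\,\nabla V\|_{L^2}\lesssim\Lambda^{-1/4}\min\bigl\{\|U\|_{W^{1,4}}\|V\|_{H^1},\ \|U\|_{H^1}\|V\|_{W^{1,4}}\bigr\}.
\end{equation}

After expanding in a basis of $\g$, we may work with real solenoidal fields $u,v$. Let $\mathsf b(u,v)$ be the vector field defined by $\mathsf b(u,v)\cdot z=u\cdot\nabla_zv$. Then
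\[
\curl(u\times v)=\nabla_vu-\nabla_uv,\qquad u\times\curl v=\mathsf b(u,v)-\nabla_uv,
\]
and $\mathsf b(u,v)+\mathsf b(v,u)=\nabla(u\cdot v)$ is annihilated by $\PP$. So it suffices to bound $\nabla_uv$, $\nabla_vu$ and $\PP\mathsf b(u,v)$. Fix a chart, and put $U^a=\mathsf E_au$ and $V^a=\mathsf E_av$. Terms bounded at each time by $\|u\|_{H^1}\|v\|_{H^1}$ are acceptable.

\smallskip\noindent
\textbf{Case 1: $\nabla_uv$ and $\nabla_vu$.} Since \eqref{tail} allows the $W^{1,4}$ norm on either factor, these two terms are treated alike. Where $\zeta=1$, the components of $\nabla_uv$ are $\gamma^{ij}U^j\partial_iV^a+O(|u||v|)$. The piece $P_1U^j$ is bounded in $L^\infty$, and $P_{>\Lambda}U^j$ is covered by \eqref{tail}.

For $2\le M\le\Lambda$ let $R_k=\partial_k\Delta^{-1}P_M$, so that $P_M=\partial_kR_k$. Then
\[
\gamma^{ij}(P_MU^j)\,\partial_iV^a=\gamma^{ij}Q_{ki}(R_kU^j,V^a)+(\gamma^{ij}\partial_iR_kU^j)\,\partial_kV^a.
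\]
The first term is summed by \eqref{summed}. For the second, note that $d=\gamma^{ij}\partial_iU^j$ is even in $x_3$, and that $|d|\lesssim|u|$ for $x_3>0$ because $\dv u=0$. The kernel of $R_k$ has the form $M^2\kappa(Mx)$ with $\kappa$ a Schwartz function. Since $\gamma$ is Lipschitz,
\begin{align*}
\|\gamma^{ij}\partial_iR_kU^j\|_{L^\infty}&\le\|R_kd\|_{L^\infty}+\|[R_k,\gamma^{ij}]\partial_iU^j\|_{L^\infty}\\
&\lesssim M^{-1/2}\bigl(\|d\|_{L^6}+\|\nabla U\|_{L^2}\bigr)\lesssim M^{-1/2}\|u\|_{H^1}.
\end{align*}
This is summable in $M$.

\smallskip\noindent
\textbf{Case 2: $\PP\mathsf b(u,v)$.} At a fixed time, test against $z\in L^2_\sol$ with $\|z\|_{L^2}\le1$. Insert a partition of unity supported in the sets $\{\zeta=1\}$. Up to acceptable terms, we are left with finitely many integrals
\[
\int_{\R^3}\tilde z^i\,U^a\,\partial_iV^b\,dx,
\]
where $\tilde z$ is $z$ times a smooth scalar function with compact support in the chart, extended by zero. Since $z\perp\nabla H^1$, both $\tilde z$ and its Euclidean divergence are bounded in $L^2(\R^3)$.

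By \eqref{tail} we may replace $U^a$ by $U=P_{\le\Lambda}U^a$. Put $Y=(1-\Delta)^{-1}\tilde z$. Then
\[
\tilde z^i=(Y^i-\partial_i\partial_kY^k)-\partial_k(\partial_kY^i-\partial_iY^k).
\]
The first bracket is bounded in $H^1\subset L^3$, so its contribution is $O(\|U\|_{L^6}\|\nabla V^b\|_{L^2})$. After an integration by parts, the other term contributes
\[
\int\partial_kY^i\,Q_{ki}(U,V^b)\,dx=O\Bigl(\max_{k,i}\|Q_{ki}(U,V^b)\|_{H^{-1}}\Bigr).
\]
Take the supremum over $z$, integrate in time, and apply \eqref{summed}.
\end{proof}

\begin{lemma}\label{compare}
Suppose that $A,E,B\in H^1$, $\dv_AE=0$, $\nu\cdot E=0$, $\nu\times B=0$ and $\|A\|_{H^1}+\|E\|_{L^2}\le R$. Then, with constants depending on $R$,
\[
X\approx1+\|E\|_{H^1}+\|B\|_{H^1}\approx1+\|\PP E\|_{H^1}+\|\PP\curl_AB\|_{L^2}.
\]
\end{lemma}

\begin{proof}
For $W=E$ or $W=B$ we have $\||A||W|\|_{L^2}\le\|A\|_{L^6}\|W\|_{L^3}\lesssim_R\|W\|_{H^1}^{1/2}$, so such products can be absorbed. This gives the first equivalence. For the second use (H1) together with
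\[
\dv E=-[A\cdot E],\quad\curl E=\curl\PP E,\quad\dv B=-[A\cdot B],\quad\curl B=\PP\curl B.
\]
The third identity is Bianchi's, and the fourth follows from (H3).
\end{proof}

\section{Local Existence \& Regularity}\label{localsec}

The local theory follows \cite{EM} and \cite{SSn}. We give the short proof in our setting.

\begin{proposition}\label{local}
Each $(A^0,E^0)\in\HH$ with $\dv_{A^0}E^0=0$ has a unique maximal solution. It conserves the energy, depends continuously on the data on compact subintervals, and continues as long as its $\HH$ norm stays bounded. For smooth compatible data it is smooth on its whole interval of existence.
\end{proposition}

\begin{proof}
The map $F$ is a bounded polynomial map of $\HH$ into itself. Indeed, $[A\cdot E]\in H^1$, so the first component of $F$ lies in $\mathcal D$. The second component lies in $H^1$. Its normal trace vanishes, by (H3) and because $[A\times A]$ and $B$ are normal on $\partial\Omega$. The contraction principle for \eqref{duhamel} now gives existence, uniqueness, continuous dependence and the continuation criterion.

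We check that the fixed point solves \eqref{YM}. Let $\Gamma=\dv_AE$. By \eqref{leray}, we have $\partial_tA=E-\nabla\Delta_\nu^{-1}\Gamma$. Since $\dv_A\curl_AB=[B\cdot B]=0$ and $[E\cdot E]=0$,
\[
\partial_t\Gamma=-[\nabla\Delta_\nu^{-1}\Gamma\cdot E],\qquad\|\partial_t\Gamma\|_{L^2}\lesssim\|E\|_{H^1}\|\Gamma\|_{L^2}.
\]
Hence $\Gamma=0$. It follows that $\partial_tB=\curl_AE$, and (H3) gives conservation of energy.

Now let the data be smooth and compatible, with formal time derivatives $\mathbf U_j\in\HH$. The constraint holds formally to all orders, so $\mathcal A\mathbf U_j=\mathbf U_{j+1}-\partial_t^jF(\mathbf U)|_{t=0}\in\HH$. Thus each $\mathbf U_j$ lies in the domain of $\mathcal A$. A mild solution of a semilinear equation with a $C^1$ nonlinearity is $C^1$ in time if its initial value lies in the domain of the generator \cite{Se1}. Applying this to \eqref{duhamel} and to its successive time derivatives, we find that $\mathbf U$ is a smooth function of $t$ with values in $\HH$.

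Suppose that $A\in C^\infty_tH^k$ for some $k\ge2$. Then $E$ and $\dv A=\dv A^0-\int_0^t[A\cdot E]$ lie in $C_t^\infty H^k$. Also $\curl B=-\partial_tE-[A\times B]$ and $\dv B=-[A\cdot B]$ lie in $C_t^\infty H^{k-1}$. By (H1), first $B\in C_t^\infty H^k$ and then $A\in C_t^\infty H^{k+1}$. Smoothness follows by induction.
\end{proof}

\section{Choice of Gauge}\label{gaugesec}

The energy does not control the gradient part of $A$ in the temporal gauge. We therefore change the gauge at each step of the iteration.

\begin{lemma}\label{initial_gauge}
For each $\EE$ there is $R_0$ with the following property. If $A\in H^2$ and $\|B\|_{L^2}^2\le2\EE$, then there is $g\in H^3(\Omega;G)$ with $\|A^g\|_{H^1}\le R_0$ and $\nu\cdot A^g=0$.
\end{lemma}

\begin{proof}
The quantity $\inf_{g\in H^2}\|A^g\|_{H^1}$ is bounded in terms of $\EE$, since otherwise a sequence would contradict Lemma \ref{uhl}. As $H^2\subset C^0$, smooth maps are dense in $H^2(\Omega;G)$. So there is a smooth $g_1$ with $\|A^{g_1}\|_{H^1}\le C(\EE)$, and $A^{g_1}\in H^2$.

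Let $\chi$ be the $\g$-valued biharmonic function with $\chi=0$ and $\partial_\nu\chi=-\nu\cdot A^{g_1}$ on $\partial\Omega$. Then $\chi\in H^3$ and $\|\chi\|_{H^2}\lesssim\|A^{g_1}\|_{H^1}$. Take $g=g_1e^\chi$.
\end{proof}

\begin{lemma}\label{parabolic}
Let $(\bar A,\bar E)$ solve \eqref{YM} on $[0,t_1]$, and let $g_0\in H^3(\Omega;G)$ satisfy $\nu\cdot\bar A(0)^{g_0}=0$. Then there are a $\g$-valued $\phi\in C_tH^1\cap L_t^2H^2$ with $\partial_\nu\phi=0$, and $g\in C_tH^2(\Omega;G)$, such that $(A,E)=(\bar A^g,\bar E^g)$ satisfies
\[
\partial_tg=g\phi,\qquad g(0)=g_0,\qquad\dv A=\phi,\qquad\nu\cdot A=0.
\]
They exist either on $[0,t_1]$, or on the compact subintervals of some $[0,T_*)$ on which $\|A\|_{H^1}$ is unbounded. Moreover $A\in C_tH^2$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the space of $\phi\in C([0,\tau];H^1)\cap L^2H^2$ with $\partial_\nu\phi=0$. Given $\phi\in\mathcal Y$, solve $\partial_tg=g\phi$ in the algebra $H^2$. The solution takes values in $G$, since the equation holds at each point of $\Omega$. The map $\phi\mapsto(A,E)\in C_t(H^1\times H^1)$ is Lipschitz on bounded sets, and differentiation gives
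\begin{equation}\label{Aeq}
\partial_tA=E+\nabla\phi+[A,\phi].
\end{equation}
Let $\tilde\phi$ solve
\[
\partial_t\tilde\phi-\Delta_\nu\tilde\phi=\dv(E+[A,\phi]),\qquad\tilde\phi(0)=\dv A(0)\in H^1.
\]
Functions in $H^{8/5}\subset L^\infty\cap W^{1,3}$ are multipliers of $H^1$, and $\|\phi\|_{L^2H^{8/5}}\lesssim\tau^{1/5}\|\phi\|_{\mathcal Y}$. Thus the $L^2$ theory of the heat equation gives
\begin{equation}\label{maxreg}
\|\tilde\phi\|_{\mathcal Y}\lesssim\|\dv A(0)\|_{H^1}+\|\dv E\|_{L^2L^2}+\tau^{1/5}\|A\|_{L^\infty H^1}\|\phi\|_{\mathcal Y}.
\end{equation}
Differences obey the same bounds. So $\phi\mapsto\tilde\phi$ is a contraction on a ball, for $\tau$ depending only on $\|g_0\|_{H^2}$, $\|\dv A(0)\|_{H^1}$ and $\sup_t\|(\bar A,\bar E)\|_\HH$. At the fixed point, \eqref{Aeq} gives $\partial_t(\dv A-\phi)=0$ in $\Omega$ and $\partial_t(\nu\cdot A)=[\nu\cdot A,\phi]$ on $\partial\Omega$. Hence $\dv A=\phi$ and $\nu\cdot A=0$.

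The construction uses only $g_0\in H^2$ and $\dv A(0)\in H^1$, so it can be restarted. Suppose that $\|A\|_{H^1}$ stays bounded. Then so does $\|\dv E\|_{L^2}\lesssim\|A\|_{L^6}\|\bar E\|_{L^3}$. Applying \eqref{maxreg} on intervals of a fixed small length bounds $\phi$ in $L^\infty H^1\cap L^2H^2$, and hence $g$ in $H^2$. The gauge therefore extends.

Finally, $\dv A=\phi$ and $\curl A=B-\frac12[A\times A]$, where $\phi,B\in C_tH^1$. Three applications of (H1) place $A$ in $C_tW^{1,3}$, then in $C_tW^{1,6}$, and then in $C_tH^2$.
\end{proof}

We now derive the equations in this gauge. Since $[\dv A,\phi]=0$, the divergence of \eqref{Aeq} is
\begin{equation}\label{phieq}
\partial_t\phi-\Delta_\nu\phi=-[A\cdot E]+[A\cdot\nabla\phi].
\end{equation}
Put $E'=-\curl_AB$, so that $\partial_tE=E'-[\phi,E]$. The form $\lb W,[U\times V]\rb$ is symmetric in its three arguments. Thus (H3) gives $\lb E',w\rb=-\lb B,\curl_Aw\rb$ for all $w\in H^1$. Differentiate this identity in the temporal gauge, and apply the result to the test field $gwg^{-1}$. This yields
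\[
\partial_t\lb E',w\rb=-\lb\curl_AE,\curl_Aw\rb-\lb[E\times B]+[\phi,E'],w\rb.
\]
The fields $[A\times A]$ and $[A\times E]$ lie in $H^1$ and are normal on $\partial\Omega$, so (H3) applies to them too. We conclude that both
\[
(u,u')=(\PP A,\PP E)\qquad\text{and}\qquad(v,v')=(\PP E,\PP E')
\]
solve \eqref{maxwell}, with forcing terms
\begin{equation}\label{forcing}
\begin{aligned}
f_u&=\PP[A,\phi],\qquad f_v=\PP[E,\phi],\\
h_u&=-\tfrac12\NN(A,A)-\PP\bigl(\tfrac12[A\times[A\times A]]+[\phi,E]\bigr),\\
h_v&=-\NN(A,E)-\PP\bigl([A\times[A\times E]]+\tfrac12[E\times[A\times A]]+[\phi,E']\bigr).
\end{aligned}
\end{equation}
By Lemma \ref{parabolic}, $f_u,f_v\in L^1H^1$ and $h_u,h_v\in L^1L^2$ on every compact interval on which the gauge exists.

\section{Global Existence}\label{globalsec}

\begin{proposition}\label{step}
For each $\EE$ there are $c>0$ and $C_*\ge2$ with the following property. If a solution of \eqref{YM} on $[0,t_1]$ has energy at most $\EE$, and $t_1\le c/\log X(0)$, then $X(t)\le C_*X(0)$ on $[0,t_1]$.
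\end{proposition}

\begin{proof}
Write $X_0=X(0)\ge2$. Apply Lemma \ref{initial_gauge} at $t=0$, and then Lemma \ref{parabolic}. This changes neither $X$ nor the energy. Let $I=[0,T]\subset[0,t_1]$ be an interval on which the gauge exists. Let $\mathsf n_u(T)$ and $\mathsf n_v(T)$ be the quantities \eqref{Snorm} for $u$ and $v$, with the forcing terms \eqref{forcing}. They are continuous in $T$.

By \eqref{energy} and Lemma \ref{compare}, there is $R=R(\EE)\ge1$ such that $\|\phi(0)\|_{L^2}\le R$ and
\begin{equation}\label{start}
\begin{aligned}
\mathsf n_u(T)&\le R+C\bigl(\|f_u\|_{L^1H^1}+\|h_u\|_{L^1L^2}\bigr),\\
\mathsf n_v(T)&\le RX_0+C\bigl(\|f_v\|_{L^1H^1}+\|h_v\|_{L^1L^2}\bigr).
\end{aligned}
\end{equation}
We assume that
\begin{equation}\label{boot}
\|\phi\|_{L^\infty L^2}\le2R,\qquad\mathsf n_u(T)\le2R,\qquad\mathsf n_v(T)\le2RX_0,
\end{equation}
and we show that $2$ can be replaced by $\frac32$ if $c$ is small. In the rest of the proof, constants may depend on $\EE$ but not on $X_0$.

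Since $A-u=\nabla\Delta_\nu^{-1}\phi$, \eqref{boot} and Lemma \ref{compare} give on $I$
\begin{equation}\label{conseq}
\|A\|_{H^1}+\|E\|_{L^2}\lesssim1,\qquad X+\|E\|_{H^1}+\|B\|_{H^1}+\|E'\|_{L^2}\lesssim X_0.
\end{equation}

\smallskip\noindent
\textbf{Step 1: The parabolic part.} Pairing \eqref{phieq} with $\phi$, we find
\[
\frac d{dt}\|\phi\|_{L^2}^2+2\|\nabla\phi\|_{L^2}^2\lesssim\|A\|_{L^6}\bigl(\|E\|_{L^2}+\|\nabla\phi\|_{L^2}\bigr)\|\phi\|_{L^3}\lesssim(1+\|\nabla\phi\|_{L^2})^{3/2}.
\]
Hence
\begin{equation}\label{phiL2}
\|\phi(t)\|_{L^2}^2+\int_0^t\|\nabla\phi\|_{L^2}^2\,ds\le R^2+CT.
\end{equation}
It follows that $A-u$ is bounded in $L^\infty H^1\cap L^2H^2\subset L^4L^8$. Together with Proposition \ref{null}, this gives
\begin{equation}\label{AL8}
\|A-u\|_{L^2H^2}+\|A\|_{L^4L^8}\lesssim1.
\end{equation}
The right side of \eqref{phieq} is bounded in $L^{8/5}$ by a multiple of
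\[
\|A\|_{L^8}\|E\|_{L^2}+\|A\|_{L^6}\|\nabla\phi\|_{L^{24/11}}\lesssim\|A\|_{L^8}+\|\phi\|_{H^{8/5}}.
\]
By \eqref{heat} and Young's inequality, $\|\phi\|_{L^1H^{8/5}}\lesssim T^{1/5}+T^{1/80}(1+\|\phi\|_{L^1H^{8/5}})$. For small $c$ we conclude that
\begin{equation}\label{phiL1}
\|\phi\|_{L^1H^{8/5}}\lesssim T^{1/80}.
\end{equation}

\smallskip\noindent
\textbf{Step 2: The null forms.} We have $\curl u=B-\frac12[A\times A]$. By (H1), \eqref{conseq} and \eqref{AL8},
\[
\|u\|_{L^1W^{1,4}}\lesssim\int_0^T\bigl(\|B\|_{L^4}+\|A\|_{L^8}^2+1\bigr)dt\lesssim T^{1/2}X_0.
\]
Proposition \ref{null} with $\Lambda=X_0^4$ now yields
\[
\|\NN(u,u)\|_{L^1L^2}+X_0^{-1}\|\NN(u,v)\|_{L^1L^2}\lesssim(T\log X_0)^{1/2}.
\]

\smallskip\noindent
\textbf{Step 3: The remaining terms.} By the symmetry of $\NN$,
\begin{align*}
\NN(A,A)&=\NN(u,u)+\NN(A-u,A+u),\\
\NN(A,E)&=\NN(u,v)+\NN(A-u,E)+\NN(E-v,u).
\end{align*}
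Let $q=24/7>3$. Since $E-v=-\nabla\Delta_\nu^{-1}[A\cdot E]$, the bounds \eqref{AL8} give
\[
\|A-u\|_{L^1W^{1,q}}\lesssim T^{1/2},\qquad\|E-v\|_{L^1W^{1,q}}\lesssim\|A\|_{L^1L^8}\|E\|_{L^\infty L^6}\lesssim T^{3/4}X_0.
\]
So \eqref{easy} controls the quadratic terms not covered by Step 2. The cubic terms in $h_u$ and $h_v$ are $O(T)$ and $O(TX_0)$ in $L^1L^2$, because $H^1\subset L^6$. The terms containing $\phi$ are controlled by \eqref{phiL1}, since functions in $H^{8/5}$ are multipliers of $L^2$ and $H^1$. Altogether,
\begin{multline*}
\|f_u\|_{L^1H^1}+\|h_u\|_{L^1L^2}+X_0^{-1}\bigl(\|f_v\|_{L^1H^1}+\|h_v\|_{L^1L^2}\bigr)\\
\lesssim T^{1/80}+(T\log X_0)^{1/2}\lesssim c^{1/80}.
\end{multline*}

For $c=c(\EE)$ small, this bound, \eqref{start} and \eqref{phiL2} improve \eqref{boot} as claimed. By continuity, \eqref{boot} and \eqref{conseq} hold for as long as the gauge exists. In particular $\|A\|_{H^1}$ stays bounded, so the gauge exists on all of $[0,t_1]$. The proposition follows from \eqref{conseq}.
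\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{smooth}]
By time reversal it is enough to consider $t\ge0$. Let $[0,T_+)$ be the maximal interval given by Proposition \ref{local}. Set $t_0=0$ and
\[
t_{k+1}=t_k+\frac{c}{\log X(0)+k\log C_*}.
\]
The energy is conserved, so the same $c$ and $C_*$ serve at every step. By induction, $X(t)\le C_*^kX(0)$ on $[0,t_k]\cap[0,T_+)$. Comparison with an integral gives
\[
t_k\ge\frac c{\log C_*}\log\Bigl(1+\frac{k\log C_*}{\log X(0)}\Bigr).
\]
Thus $t_k\to\infty$, and \eqref{growth} holds on $[0,T_+)$.

Suppose that $T_+<\infty$, and return to the temporal gauge. Since $|\nabla|E||\le|\nabla_AE|$, and likewise for $B$, both $E$ and $B$ are bounded in $L^6$ on $[0,T_+)$. Integrating $\partial_tA=E$ bounds $A$ in $L^6$. The bound on $X$ then controls $E$ and $B$ in $H^1$, and another integration bounds $A$ in $H^1$.

Consequently $\|[A\times A]\|_{H^1}\lesssim1+\|A\|_{H^2}^{1/2}$. Using (H1) and $\partial_t\dv A=-[A\cdot E]$, we obtain
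\[
\|A(t)\|_{H^2}\lesssim1+\|\dv A(t)\|_{H^1}\lesssim1+\int_0^t\|A(s)\|_{H^2}\,ds,
\]
with constants depending on the data and on $T_+$. By Gr\"onwall's inequality the $\HH$ norm stays bounded, which contradicts the maximality of $T_+$. Hence $T_+=\infty$. The other assertions of both theorems follow from Proposition \ref{local}.
\end{proof}

\section{Proofs of Estimates}\label{proofsec}

It remains to prove Proposition \ref{bilinear}. We work on $\R^3$, and constants depend only on $\gamma$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{comm}
Let $m$ be a Hilbert space valued symbol with $|\partial^\alpha m|\le\mu^{-|\alpha|}$ for $|\alpha|\le6$. Then $\|[m(D),b]f\|_{L^2}\lesssim\mu^{-1}\|\nabla b\|_{L^\infty}\|f\|_{L^2}$.
\end{lemma}

\subsection{Reduction to Half Waves}

Fix $N\ge2$. We say that $s(x,\xi)$ has order $r$ if it is supported in $N/16\le|\xi|\le16N$ and $|\partial_\xi^\alpha s|+|\nabla_x\partial_\xi^\alpha s|\lesssim_\alpha N^{r-|\alpha|}$ for all $\alpha$. A Fourier series in $\xi$ gives
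\begin{equation}\label{series}
s(x,D)=N^r\sum_{k\in\mathbb Z^3}b_k(x)m_k(D),\qquad|\partial^\alpha m_k|\lesssim_\alpha\lb k\rb^{|\alpha|}N^{-|\alpha|},
\end{equation}
where $\|b_k\|_{W^{1,\infty}}$ decays rapidly in $k$. Let $s'$ have order $r'$. By Lemma \ref{comm} we have, as operators on $L^2$,
\begin{equation}\label{calculus}
\begin{gathered}
s(x,D)=O(N^r),\qquad s(x,D)^*=\bar s(x,D)+O(N^{r-1}),\\
s(x,D)s'(x,D)=(ss')(x,D)+O(N^{r+r'-1}).
\end{gathered}
\end{equation}

Let $p(x,\xi)=(\gamma^{ij}(x)\xi_i\xi_j)^{1/2}$. Choose a real symbol $\psi_N(\xi)$ of order $0$ which equals $1$ for $N/8\le|\xi|\le8N$. Set $p_N=(p\psi_N)(x,D)$ and $q_N=(\psi_N/p)(x,D)$.

A \emph{half wave} of frequency $N$ and sign $\sigma=\pm1$ on an interval $J$, $|J|\le1$, is a function $w$ with spatial Fourier support in $N/4\le|\xi|\le4N$ and
\[
\|w\|_J:=\|w\|_{L^\infty(J;L^2)}+\|(\partial_t-i\sigma p_N)w\|_{L^1(J;L^2)}<\infty.
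\]
Since $p_N-p_N^*=O(1)$, we have for $t_0\in J$
\begin{equation}\label{halfenergy}
\|w\|_J\lesssim\|w(t_0)\|_{L^2}+\|(\partial_t-i\sigma p_N)w\|_{L^1(J;L^2)}.
\end{equation}

\begin{lemma}\label{half}
If $u\in Z(I)$ and $N\ge2$, then $u_N=u_N^++u_N^-$, where $u_N^\pm$ are half waves of frequency $N$ and sign $\pm1$, and $\sum_{N\ge2}N^2\|u_N^\pm\|_I^2\lesssim\|u\|_Z^2$.
\end{lemma}

\begin{proof}
Take a representation $(u',f,h)$ which nearly attains $\|u\|_Z$. Let $r_N=\partial_i[P_N,\gamma^{ij}]\partial_ju$. By \eqref{calculus},
\[
\partial_tu_N=u_N'+f_N,\qquad\partial_tu_N'=-p_N^2u_N+O(N)u_N+h_N+r_N.
\]
Let $\tilde P_N$ be a multiplier of order $0$, supported in $N/4\le|\xi|\le4N$, with $\tilde P_NP_N=P_N$. Define
\[
u_N^\pm=\tfrac12\bigl(u_N\mp i\tilde P_Nq_Nu_N'\bigr).
\]
By \eqref{calculus}, $\tilde P_Nq_Np_N^2u_N=p_Nu_N+O(1)u_N$ and $p_N\tilde P_Nq_Nu_N'=u_N'+O(N^{-1})u_N'$. Thus, with $L^2$ norms at a fixed time,
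\[
N\|(\partial_t\mp ip_N)u_N^\pm\|\lesssim N\|u_N\|+\|u_N'\|+N\|f_N\|+\|h_N\|+\|r_N\|.
\]
Now apply \eqref{halfenergy} and take the $\ell^2$ norm in $N$, using Minkowski's inequality and \eqref{CMeq}.
\end{proof}

\subsection{An Interaction Virial Estimate}

\begin{lemma}\label{virial}
There is $\varepsilon\in(0,\frac1{10})$, depending only on $\gamma$, with the following property. Let $2\le M\le N$, $0<\theta\le1$ and $|J|\le\theta$. Let $w_1,w_2$ be half waves of frequencies $M,N$ and of any signs. Suppose that the Fourier support of $w_j$ lies in $\{|\xi/|\xi|-\omega_j|\le\varepsilon\theta\}$, where $|\omega_j|=1$. Suppose also that either $M\theta^3\le1$, or $|\omega_1\pm\omega_2|\ge\theta$ for both signs. Then
\begin{multline*}
\mathcal W(w_1,w_2):=\int_J\iint\frac{|w_1(t,x)|^2|w_2(t,y)|^2}{\lb M\theta(x-y)\rb^{10}}\,dx\,dy\,dt\\
\lesssim\min\Bigl(\theta,\frac1{M\theta^2}\Bigr)\|w_1\|_J^2\|w_2\|_J^2.
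\end{multline*}
\end{lemma}

\begin{proof}
Normalize $\|w_j\|_J=1$. The bound $\mathcal W\le\theta$ is trivial, so we may assume that $M\theta^3>1$. Put $\delta=\varepsilon\theta$, $N_1=M$ and $N_2=N$, and let $\sigma_j$ be the sign of $w_j$. Until $\varepsilon$ is chosen, all constants are independent of it.

\smallskip\noindent
\textbf{Step 1: Transport and dispersion.} Let $n_j=\sigma_j\omega_j$ and $c_j(x)=\nabla_\xi p(x,n_j)$. The real symbol $\sigma_jp(x,\xi)-c_j(x)\cdot\xi$ is homogeneous of degree one, and it vanishes to second order on the ray through $\omega_j$. Multiply it by a real cutoff which equals $1$ on the Fourier support of $w_j$ and is adapted to a slightly larger sector. The resulting symbol $s_j$ satisfies
\[
|(N_j\partial_\parallel)^k(N_j\delta\,\partial_\perp)^\alpha s_j|\lesssim_{k,\alpha}N_j\delta^2,
\]
where the $\xi$ derivatives are taken parallel and perpendicular to $\omega_j$. The same bounds hold for $\nabla_xs_j$.

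The kernel of $s_j(x,D)$ is therefore $O(N_j\delta^2k_j(x-x'))$, where
\begin{gather*}
k_j(z)=N_j^3\delta^2\bigl(1+N_j|z_\parallel|+N_j\delta|z_\perp|\bigr)^{-20},\\
\int|z|^rk_j(z)\,dz\lesssim(N_j\delta)^{-r}\qquad(0\le r\le3).
\end{gather*}
The kernel of $s_j(x,D)-s_j(x,D)^*$ has an additional factor $|x-x'|$, so this operator is $O(\delta)$ on $L^2$. Let $\mathcal T_j$ be the symmetric part of $s_j(x,D)$, with kernel $\mathcal K_j$. Then
\[
\partial_tw_j=c_j\cdot\nabla w_j+i\mathcal T_jw_j+F_j,\qquad\|F_j\|_{L^1(J;L^2)}\lesssim1.
\]
For a real, bounded, Lipschitz function $\Psi$ it follows that
\begin{multline}\label{identity}
\frac d{dt}\int\Psi|w_j|^2=-\int\bigl(c_j\cdot\nabla\Psi+\Psi\dv c_j\bigr)|w_j|^2+2\operatorname{Re}\int\Psi F_j\overline{w_j}\\
+i\iint\bigl(\Psi(x)-\Psi(x')\bigr)\mathcal K_j(x,x')w_j(x')\overline{w_j(x)}\,dx'\,dx.
\end{multline}

\smallskip\noindent
\textbf{Step 2: The weight.} Let $\mathbf e=(n_1-n_2)/|n_1-n_2|$, and let $\angle$ be the angle between $n_1$ and $n_2$ in the inner product $\gamma(x)$. Since $\nabla_\xi p=\gamma\xi/p$,
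\[
\bigl(c_1(x)-c_2(x)\bigr)\cdot(n_1-n_2)=\bigl(p(x,n_1)+p(x,n_2)\bigr)(1-\cos\angle)\gtrsim|n_1-n_2|^2.
\]
We have $|n_1-n_2|\ge\theta$, and $c_2$ is Lipschitz. So there is $c_0>0$ with
\begin{equation}\label{transversal}
\mathbf e\cdot\bigl(c_1(x)-c_2(y)\bigr)\ge c_0\theta-C\delta\qquad\text{for }|x-y|\le2\delta.
\end{equation}

Let $0\le\chi\le1$ be smooth, equal to $1$ for $|z|\le1$, and supported in $|z|\le2$. With $\ell=(M\delta)^{-1}$, define
\[
\Phi(z)=\arctan(z\cdot\mathbf e/\ell)\,\chi(z/\delta),\qquad\varrho(z)=\ell^{-1}\lb z\cdot\mathbf e/\ell\rb^{-2}\chi(z/\delta).
\]
Then $\nabla\Phi=\varrho\,\mathbf e+O(\delta^{-1})$. Varying the two factors of $\Phi$ one at a time, we also have
\begin{equation}\label{slow}
|\Phi(z+z')-\Phi(z)|\lesssim|z'|\lb z'/\ell\rb^2\varrho(z)+|z'|/\delta.
\end{equation}

\smallskip\noindent
\textbf{Step 3: Monotonicity.} Set
\[
\mathcal V=\iint\Phi(x-y)|w_1(x)|^2|w_2(y)|^2,\qquad\mathcal M=\iint\varrho(x-y)|w_1(x)|^2|w_2(y)|^2.
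\]
Note that $|\mathcal V|\lesssim1$. We differentiate $\mathcal V$ by applying \eqref{identity} in each variable. By \eqref{transversal}, the terms containing $c_1$ and $c_2$ contribute at most $-(c_0\theta-C\delta)\mathcal M+C\delta^{-1}$.

In the last term of \eqref{identity} we use $2|w_j(x)w_j(x')|\le|w_j(x)|^2+|w_j(x')|^2$ and the symmetry of $|\Psi(x)-\Psi(x')|k_j(x-x')$. Since $(N_j\delta)^{-1}\le\ell$, \eqref{slow} gives
\[
N_j\delta^2\int|\Phi(z+z')-\Phi(z)|\,k_j(z')\,dz'\lesssim\delta\varrho(z)+1.
\]
So the terms containing $\mathcal K_j$ contribute at most $C\delta\mathcal M+C$. We arrive at
\[
\frac{d\mathcal V}{dt}\le-(c_0\theta-C\delta)\mathcal M+C\delta^{-1}+C\|F_1\|_{L^2}+C\|F_2\|_{L^2}.
\]
Fix $\varepsilon$ so that $C\varepsilon\le c_0/2$. Since $|J|\le\theta$, integration gives $\int_J\mathcal M\,dt\lesssim\theta^{-1}$.

Finally, considering $|z|\le\delta$ and $|z|>\delta$ separately, we have $\lb M\theta z\rb^{-10}\le\ell\varrho(z)+(M\theta\delta)^{-10}$. As $M\theta^2>1$, it follows that
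\[
\mathcal W\lesssim\ell\theta^{-1}+(M\theta^2)^{-10}\lesssim(M\theta^2)^{-1}.\qedhere
\]
\end{proof}

\subsection{Angular Decomposition}

From now on $\varepsilon$ is fixed. Given $\theta\le1$, cover the unit sphere by boundedly overlapping caps $\kappa$ of radius $\varepsilon\theta$, with centers $\omega_\kappa$. Let $\chi_\kappa$ be a smooth partition of unity adapted to these caps. For a half wave $w$ of frequency $N$, let $w^\kappa=\Pi_\kappa w$, where $\Pi_\kappa$ has symbol $\chi_\kappa(\xi/|\xi|)\psi_N(\xi)$.

\begin{lemma}\label{angular}
If $|J|\le\theta$, then $\sum_\kappa\|w^\kappa\|_J^2\lesssim\|w\|_J^2$.
\end{lemma}

\begin{proof}
Up to a constant factor, the $\ell^2$-valued symbol of $(\Pi_\kappa)_\kappa$ satisfies the hypothesis of Lemma \ref{comm} with $\mu=N\theta$. Expanding $p_N$ as in \eqref{series}, we get
\[
\Bigl(\sum_\kappa\|[\Pi_\kappa,p_N]w\|_{L^2}^2\Bigr)^{1/2}\lesssim\theta^{-1}\|w\|_{L^2}.
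\]
Apply \eqref{halfenergy} to each $w^\kappa$ and use Minkowski's inequality. The factor $\theta^{-1}$ is cancelled by the length of $J$.
\end{proof}

\subsection{Proof of Proposition \ref{bilinear}: Null Forms for Lipschitz Metrics}

Define $\alpha_1(u)=\|u_1\|_{L^\infty H^1}$ and $\alpha_N(u)=N(\|u_N^+\|_I+\|u_N^-\|_I)$ for $N\ge2$. Lemma \ref{half} gives the bound on $\sum\alpha_N^2$. If an input has frequency $1$, the estimates follow from Bernstein's inequality.

We may therefore consider half waves $w_1,w_2$ of frequencies $2\le M\le N$, with $\|w_j\|_I=1$. Let $\mathcal B_b(w_1,w_2)$ be the bilinear Fourier multiplier with symbol $b(\xi,\eta)$. Put $\lambda=\min(K,M)$. Both \eqref{B1} and \eqref{B2}, with either ordering of the frequencies, follow from
\begin{equation}\label{goal}
\|P_K\mathcal B_b(w_1,w_2)\|_{L^2L^2}\lesssim\lambda MN,\qquad b=(\xi_i\eta_j-\xi_j\eta_i)\,b_1(\xi/M)\,b_2(\eta/N),
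\end{equation}
where $b_1,b_2$ are fixed smooth functions with compact support in $\R^3\setminus\{0\}$.

Let $\vartheta=|\xi\times\eta|/(|\xi||\eta|)$. Choose a smooth function $\rho$ which equals $1$ on $[0,4]$ and vanishes on $[8,\infty)$. For dyadic $\theta\in[M^{-1},\frac12]$ define
\[
m_\theta=\rho(\vartheta/\theta)-\rho(2\vartheta/\theta)\quad\text{if }\theta>M^{-1},\qquad m_{1/M}=\rho(M\vartheta).
\]
Then $\sum_\theta m_\theta=1$. If $K\ll M$, the left side of \eqref{goal} vanishes unless $N\approx M$. In that case $|\xi\times\eta|=|\xi\times(\xi+\eta)|\lesssim MK$. So in all cases only the angles
\begin{equation}\label{angles}
\theta\lesssim\lambda/M
\end{equation}
contribute.

Fix such a $\theta$, and an interval $J\subset I$ with $|J|\le\theta$. Write $\kappa\sim\kappa'$ if $m_\theta$ is not identically zero on $\kappa\times\kappa'$. Each cap has $O(1)$ partners. For $\kappa\sim\kappa'$, Lemma \ref{virial} applies to $w_1^\kappa$ and $w_2^{\kappa'}$. Indeed, either $\theta=M^{-1}$, or $|\omega_\kappa\pm\omega_{\kappa'}|\ge2\theta-2\varepsilon\theta\ge\theta$. Write $\mathcal W=\mathcal W(w_1^\kappa,w_2^{\kappa'})$.

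The Fourier supports of $w_1^\kappa$ and $w_2^{\kappa'}$ lie in boxes with the common axis $\R\omega_\kappa$ and with dimensions comparable to $M\times M\theta\times M\theta$ and $N\times N\theta\times N\theta$. On the product of these boxes, $bm_\theta$ has size $O(\theta MN)$ and is smooth at the corresponding scales. Inserting cutoffs and inverting the Fourier transform, we obtain
\begin{equation}\label{translates}
\begin{gathered}
\mathcal B_{bm_\theta}(w_1^\kappa,w_2^{\kappa'})=\iint k(y,z)F_{y,z}\,dy\,dz,\qquad F_{y,z}=w_1^\kappa(\cdot-y)\,w_2^{\kappa'}(\cdot-z),\\
\iint|k(y,z)|\lb M\theta(y-z)\rb^5\,dy\,dz\lesssim\theta MN.
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{bernstein}
\|P_KF_{y,z}\|_{L^2(J\times\R^3)}^2\lesssim\lambda(M\theta)^2\lb M\theta(y-z)\rb^{10}\,\mathcal W.
\end{equation}

\smallskip\noindent
\textbf{Case A: $K\gtrsim M$.} We discard $P_K$. The Fourier support of $w_1^\kappa$ gives
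\[
|w_1^\kappa(x)|^2\lesssim M(M\theta)^2\int\lb M\theta x'\rb^{-10}|w_1^\kappa(x-x')|^2\,dx',
\]
and \eqref{bernstein} follows.

\smallskip\noindent
\textbf{Case B: $K\ll M\approx N$.} The Fourier support of $F=F_{y,z}$ lies within distance $O(M\theta)$ of the axis, and $M\theta\lesssim K$ by \eqref{angles}. So $P_KF=P_K\Pi F$, where $\Pi$ is a smooth multiplier adapted to a box of dimensions comparable to $K\times M\theta\times M\theta$. Estimating the kernel of $\Pi^*\Pi$, we have at each time
\[
\|\Pi F\|_{L^2}^2\lesssim K(M\theta)^2\iint\lb M\theta(x-x')\rb^{-10}|F(x)||F(x')|\,dx\,dx'.
\]
Now \eqref{bernstein} follows from
\[
2|F(x)||F(x')|\le|w_1^\kappa(x-y)|^2|w_2^{\kappa'}(x'-z)|^2+|w_1^\kappa(x'-y)|^2|w_2^{\kappa'}(x-z)|^2.
\]

\smallskip
We combine \eqref{translates}, \eqref{bernstein} and Lemma \ref{virial}. We sum over $\kappa\sim\kappa'$ by the Cauchy-Schwarz inequality and Lemma \ref{angular}. We then add the squares over $O(\theta^{-1})$ intervals $J$ covering $I$. The result is
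\begin{equation}\label{fixedangle}
\|P_K\mathcal B_{bm_\theta}(w_1,w_2)\|_{L^2L^2}\lesssim(\theta MN)\cdot\theta^{-1/2}\cdot\lambda^{1/2}M\theta\cdot\min\Bigl(\theta,\frac1{M\theta^2}\Bigr)^{1/2}.
\end{equation}
The right side is at most $\theta^{1/2}(\lambda M)^{1/2}MN$. Summing over the angles \eqref{angles} proves \eqref{goal}.

For \eqref{B3}, take $M=N$ and consider the ordinary product, without $P_K$. The same argument, using Case A, gives \eqref{fixedangle} with $\lambda=N$ and without the factor $\theta MN$. Hence
\[
\|w_1w_2\|_{L^2L^2}\lesssim\sum_\theta\min\bigl(\theta N^{3/2},\theta^{-1/2}N\bigr)\lesssim N^{7/6}.
\]
Therefore $\|u_N\|_{L^4L^4}^2\lesssim N^{7/6-2}\alpha_N(u)^2$, which is \eqref{B3}.\qed

\appendix
\section{Proof of the Commutator Lemma}\label{app}

We prove Lemma \ref{comm}. By scaling we may take $\mu=1$ and $\|\nabla b\|_{L^\infty}=1$. For $n\in\mathbb Z^3$, let $\mathbf 1_n$ be the indicator function of the unit cube centered at $n$. Plancherel's theorem and the Leibniz rule give
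\[
\|\lb x-n\rb^6\,m(D)\mathbf 1_nf\|_{L^2}\lesssim\|\mathbf 1_nf\|_{L^2}.
\]
The commutator does not change if $b$ is replaced by $b-b(n)$. This function is $O(1)$ on the cube centered at $n$, and $O(\lb n'-n\rb)$ on the cube centered at $n'$. Hence
\[
\|\mathbf 1_{n'}[m(D),b]\mathbf 1_nf\|_{L^2}\lesssim\lb n'-n\rb^{-5}\|\mathbf 1_nf\|_{L^2}.
\]
Young's inequality on $\mathbb Z^3$ completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{BG} H. Brezis, T. Gallou\"et, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980).

\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008).

\bibitem{CG} N. Charalambous, L. Gross, \emph{The Yang-Mills heat semigroup on three-manifolds with boundary}, Comm. Math. Phys. 317 (2013).

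\bibitem{bag} A. Chodos, R. L. Jaffe, K. Johnson, C. B. Thorn, V. F. Weisskopf, \emph{New extended model of hadrons}, Phys. Rev. D 9 (1974).

\bibitem{CS} P. T. Chru\'sciel, J. Shatah, \emph{Global existence of solutions of the Yang-Mills equations on globally hyperbolic four dimensional Lorentzian manifolds}, Asian J. Math. 1 (1997).

\bibitem{CM} R. Coifman, Y. Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier 28 (1978).

\bibitem{CHT} J. Colliander, J. Holmer, N. Tzirakis, \emph{Low regularity global well-posedness for the Zakharov and Klein-Gordon-Schr\"odinger systems}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{CT} E. Compaan, N. Tzirakis, \emph{Low-regularity global well-posedness for the Klein-Gordon-Schr\"odinger system on $\R^+$}, arXiv preprint (2018).

\bibitem{EM} D. M. Eardley, V. Moncrief, \emph{The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space I, II}, Comm. Math. Phys. 83 (1982).

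\bibitem{Gh} S. Ghanem, \emph{The global non-blow-up of the Yang-Mills curvature on curved space-times}, J. Hyperbolic Differ. Equ. 13 (2016).

\bibitem{GV} J. Ginibre, G. Velo, \emph{The Cauchy problem for coupled Yang-Mills and scalar fields in the temporal gauge}, Comm. Math. Phys. 82 (1981).

\bibitem{ILP} O. Ivanovici, G. Lebeau, F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case}, Ann. of Math. 180 (2014).

\bibitem{KM1} S. Klainerman, M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{KM2} S. Klainerman, M. Machedon, \emph{Finite energy solutions of the Yang-Mills equations in $\R^{3+1}$}, Ann. of Math. 142 (1995).

\bibitem{KRT} S. Klainerman, I. Rodnianski, T. Tao, \emph{A physical space approach to wave equation bilinear estimates}, J. Anal. Math. 87 (2002).

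\bibitem{LST} B. Liu, P. Smith, D. Tataru, \emph{Local wellposedness of Chern-Simons-Schr\"odinger}, Int. Math. Res. Not. (2014).

\bibitem{Oh} S.-J. Oh, \emph{Finite energy global well-posedness of the Yang-Mills equations on $\R^{1+3}$: an approach using the Yang-Mills heat flow}, Duke Math. J. 164 (2015).

\bibitem{P} F. Planchon, \emph{On the cubic NLS on 3D compact domains}, J. Inst. Math. Jussieu 13 (2014).

\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Sch} G. Schwarz, \emph{Hodge decomposition: a method for solving boundary value problems}, Lecture Notes in Math. 1607, Springer, 1995.

\bibitem{SSn} G. Schwarz, J. \'Sniatycki, \emph{Yang-Mills and Dirac fields in a bag, existence and uniqueness theorems}, Comm. Math. Phys. 168 (1995).

\bibitem{Se1} I. Segal, \emph{Non-linear semi-groups}, Ann. of Math. 78 (1963).

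\bibitem{Se2} I. Segal, \emph{The Cauchy problem for the Yang-Mills equations}, J. Funct. Anal. 33 (1979).

\bibitem{SS1} H. F. Smith, C. D. Sogge, \emph{Null form estimates for $(1/2,1/2)$ symbols and local existence for a quasilinear Dirichlet-wave equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

\bibitem{SS2} H. F. Smith, C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).

\bibitem{T1} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).

\bibitem{T2} D. Tataru, \emph{Null form estimates for second order hyperbolic operators with rough coefficients}, Contemp. Math. 320 (2003).

\bibitem{U} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem{WZ} S. Wang, Y. Zhou, \emph{Physical space approach to wave equation bilinear estimates revisit}, arXiv:2303.13081.

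\bibitem{We} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\end{thebibliography}

\end{document}
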